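# Markov partitions are fractal: the sharp dimension of their boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every hyperbolic automorphism and every expanding endomorphism of $\mathbb T^d$ we compute the infimum, over all Markov partitions, of the Hausdorff dimension of the boundary. It equals $d-\min(\log|\lambda'|/\log|\lambda|)$, where $\lambda,\lambda'$ range over Galois conjugate eigenvalues on the same side of the unit circle. We also determine exactly when the boundary can have dimension $d-1$, and when it can have $\sigma$-finite $(d-1)$-dimensional measure. The lower bounds apply also to integral self-affine tiles and Rauzy fractals.

## 1. Introduction

### Previous results

Hyperbolic automorphisms of $\mathbb T^2$ have Markov partitions into parallelograms [AW]. Bowen [B2] showed that on $\mathbb T^3$ the boundary is never piecewise smooth. Cawley [C] proved that a hyperbolic toral automorphism has a piecewise smooth Markov partition if and only if some power is rationally similar to a direct sum of $2\times2$ blocks. Hughes and de Jong [HJ] proved the analogue for expanding endomorphisms, with $1\times1$ blocks, using Mañé's theorem on rectifiable curves [M]. They also bounded the dimension of the boundary from above.

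These theorems exclude smoothness, but they do not show that the boundary is a fractal. In that direction, Urbański [U] bounded from below the *box* dimension of a continuum with non-dense orbit, under hypotheses on the matrix. Particular partitions and tiles have been constructed, and their dimensions estimated from their combinatorics [Be, IO, V]. To our knowledge, no general result gave Hausdorff dimension greater than $d-1$ for all Markov partitions. We find the optimal bound for every matrix.

### Definitions

Throughout, $A$ is a nonsingular integer $d\times d$ matrix with no eigenvalue of modulus $1$. Write $\mathbb R^d=E^u\oplus E^s$ and $x=x^u+x^s$. A *rectangle* is a nonempty compact set $R=R^u+R^s$ with $R^u\subset E^u$ and $R^s\subset E^s$. Write $R\to S$ if $AR^u\supset S^u$ and $AR^s\subset S^s$.

Suppose $A$ is expanding or unimodular. A *Markov partition* $\mathcal M$ is a locally finite, $\mathbb Z^d$-periodic cover of $\mathbb R^d$ by rectangles such that:

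- each rectangle is the closure of its interior, and the interiors are disjoint;
- $R\to S$ whenever $\operatorname{int}AR$ meets $\operatorname{int}S$.

Put $\partial\mathcal M=\bigcup_{R\in\mathcal M}\partial R$. Markov partitions of the torus in the sense of [B1] or [HJ] lift to such covers after refinement. Conversely, scaling $\mathcal M$ by $1/q$, for a large integer $q$, gives a Markov partition of the torus. Neither operation affects the properties of $\partial\mathcal M$ considered here.

Define
$$\kappa(A)=\min\Big\{\frac{\log|\lambda'|}{\log|\lambda|}:\ \lambda,\lambda'\text{ Galois conjugate eigenvalues on the same side of the unit circle}\Big\}.$$
We allow $\lambda=\lambda'$, so $0<\kappa(A)\le1$. Call an eigenvalue *elementary* if some positive power of it is an integer or a real quadratic unit.

### New results

**Theorem A.** *Let $A$ be expanding or unimodular. Every rectangle $R$ of every Markov partition satisfies $\dim_H\partial R\ge d-\kappa(A)$. Moreover,*
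$$\inf_{\mathcal M}\dim_H\partial\mathcal M=\inf_{\mathcal M}\overline{\dim}_B\,(\partial\mathcal M/\mathbb Z^d)=d-\kappa(A).$$

**Theorem B.** *Let $A$ be expanding or unimodular.*

1. *Some Markov partition has $\dim_H\partial\mathcal M=d-1$ if and only if all eigenvalues are elementary.*
2. *Some Markov partition has boundary of $\sigma$-finite $\mathcal H^{d-1}$ measure if and only if all eigenvalues are elementary and $A$ is diagonalizable over $\mathbb C$. In that case there is a polyhedral Markov partition.*

Part 2 recovers the existence criteria of Bowen, Cawley and Hughes–de Jong, with smoothness weakened to $\sigma$-finite area. Here are three further consequences.

- For odd $d$, every Markov partition of every hyperbolic automorphism of $\mathbb T^d$ has boundary of dimension greater than $d-1$.
- For characteristic polynomial $x^3-x^2-2x+1$ the infimum is $2.625\ldots$. For $x^3-x^2-x-1$ it is $2$ and is not attained.
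- For $\left(\begin{smallmatrix}2&1\\0&2\end{smallmatrix}\right)$ the boundary can have dimension $1$, but never has $\sigma$-finite length.

We do not decide when the infimum is attained in the case $\kappa(A)<1$.

The lower bounds come from a more general theorem. Put $V=E^u$ and $u=\dim V$, and assume $u\geq 1$. An *integral system* is a finite family of nonempty compact sets $\Omega_a\subset V$ such that each $A\Omega_a$ is a finite union of sets $\Omega_b+e^u$ with *digits* $e\in\mathbb Z^d$. Overlaps are allowed. Define $\kappa^u(A)$ like $\kappa(A)$, using only the eigenvalues outside the unit circle.

**Theorem C.** *Let $\Omega$ be a member of an integral system, with nonempty interior in $V$.*

1. *$\dim_H\partial\Omega\ge u-\kappa^u(A)$.*
2. *If some eigenvalue of $A|_V$ has no real positive power, then $\dim_H\partial\Omega>u-1$.*
3. *If $A|_V$ is not diagonalizable over $\mathbb C$, then $\mathcal H^{u-1}$ is not $\sigma$-finite on $\partial\Omega$.*

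This applies to every integral self-affine tile. It also applies to the pieces of the Rauzy fractal of an irreducible unimodular Pisot substitution on $d\ge3$ letters. These have nonempty interior and form an integral system for the inverse of the incidence matrix [SW]. All powers of a Pisot number have the same degree, so parts 1 and 2 show that their boundaries always have dimension greater than $d-2$.

### Method and conventions

We find inside $\partial\Omega$ a self-affine set with many digits (§4). This alone does not bound Hausdorff dimension, since the digits could pile up in columns, as in a Bedford–McMullen carpet. An entropy theorem for projections (§2) shows that Galois conjugacy prevents this. Its proof follows the strategy of Hochman [H], with non-conformal scales as in Rapaport [R1]. The results of [R1, F, R2] concern real diagonal matrices. We need rotations, Jordan blocks and reducible matrices as well, so we give a direct proof.

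We use a norm $|x|=\max(|x^u|,|x^s|)$, Euclidean on each factor, for which $A^{-1}|_{E^u}$ and $A|_{E^s}$ are strict contractions. We scale it so that every point is within distance $1$ of $\mathbb Z^d$. "Invariant" means $A$-invariant. Quotients of $V$ carry the quotient norm, and $J(Z)=|\det A|_Z|$ for an invariant subquotient $Z$. In §§2–5, operator norms are taken on $V$. Positive constants $c,C$ may change from line to line.

## 2. Entropy of projections

In each quotient of $V$ fix a grid of unit cubes, called *cells*. For a bounded random vector $T$, let $H[T]$ be the Shannon entropy of the cell containing $T$. We use three standard facts.

**(E1)** Translations and bounded perturbations of $T$ change $H[T]$ by $O(1)$.

**(E2)** For $a\le b$ and any $\sigma$-algebra $\mathcal F$,
$$H[A^bT]-H[A^aT]\ge H[A^bT\mid\mathcal F]-H[A^aT\mid\mathcal F]-O(1).$$
Indeed, up to $O(1)$ the left side is the entropy of the cell of $A^bT$ given that of $A^aT$, and conditioning reduces entropy. In particular the left side is at least $-O(1)$.

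**(E3)** If $T,Y_1,\dots,Y_k$ are independent, then $H[T+Y_1]\ge H[T]-O(1)$ and
$$H\Big[T+\sum_iY_i\Big]-H[T]\le\sum_i\big(H[T+Y_i]-H[T]\big)+O(k).$$
This is the Kaimanovich–Vershik inequality [KV], applied after rounding each variable to the grid.

Let $e_1,e_2,\dots$ be independent, identically distributed and finitely supported in $\mathbb Z^d$. Put
$$X=\sum_{n\ge1}A^{-n}e_n^u,\qquad M_n=\sum_{j=1}^nA^{n-j}e_j\in\mathbb Z^d.$$
Then $|M_n^s|=O(1)$ and $A^nX=M_n^u+X_n$, where $X_n$ is a copy of $X$ independent of $e_1,\dots,e_n$.

For an invariant subspace $U\subset V$ let $a_n=H[A^nX\bmod U]$. Conditioning on $e_1,\dots,e_m$ in (E2) gives $a_{m+n}\ge a_m+a_n-O(1)$. Also $a_n=O(n)$. Hence $h(U)=\lim a_n/n$ exists. It does not increase when $U$ is enlarged.

**Theorem 2.1.** *Let $W\subset\mathbb R^d$ be a rational invariant subspace on which $A$ has irreducible characteristic polynomial, and let $W^u=W\cap V$. For every invariant $U\subset W^u$,*
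$$h(U)\ge\min\{h(0),\ h(W^u)+\log J(W^u/U)\}.$$

*Proof.* It suffices to prove the following claim and iterate it: if $U\ne W^u$ and $h(U)<h(0)$, there is an invariant $U'$ with
$$U\subsetneq U'\subset W^u,\qquad h(U)\ge h(U')+\log J(U'/U).\tag{1}$$
Suppose there is no such $U'$. We work in $V/U$ and write $X$ also for its image there. Put $h=h(U)$ and $Z_0=W^u/U$. Let $t$ be uniform on $[0,1]$ and independent of $X$, and set
$$\varphi_n(v)=H[A^n(X+tv)],\qquad \Theta=\{v\in Z_0:\tfrac12\le|v|\le1\}.$$

**Step 1. There is $\eta>0$ such that $\varphi_n(v)\ge n(h+\eta)-O(1)$ uniformly for $v\in\Theta$.**

First suppose that $\varphi_n(v)-nh$ is bounded above for some $v\in\Theta$. Conditioning on $e_1,\dots,e_j$ gives $\varphi_n(A^jv)\le\varphi_{n+j}(v)+O(1)$. Let $v,Av,\dots,A^{r-1}v$ be a basis of the invariant subspace $U'/U$ generated by $v$. Let $Y=\sum_{j<r}t_jA^jv$, with independent uniform $t_j$. By (E3),
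$$H[A^n(X+Y)]\le nh+o(n).$$
On the other hand, the cell of $A^n(X+Y)$ determines that of $A^nX\bmod U'$ up to $O(1)$ choices. Given $X$, it has entropy at least $n\log J(U'/U)-O(1)$, because $Y$ is uniform on a parallelepiped in $U'/U$. The chain rule gives (1), contrary to assumption. Thus
$$\sup_m(\varphi_m(v)-mh)=\infty\quad\text{for every }v\in\Theta.\tag{2}$$

Given $v\in\Theta$ and $m$, put $q=\lceil|A^mv|\rceil$ and $v'=A^mv/q\in\Theta$. Conditioning on $e_1,\dots,e_m$ and $\lfloor qt\rfloor$ in (E2) gives
$$\varphi_{m+n}(v)\ge\varphi_m(v)+\varphi_n(v')-C_0,\tag{3}$$
with $C_0$ independent of $m,n,v$. By (2), (E1) and compactness, there is $m_0$ such that each $v\in\Theta$ has some $1\le m\le m_0$ with $\varphi_m(v)\ge mh+C_0+1$. Iterating (3) proves Step 1 with $\eta=1/m_0$.

**Step 2. Fix $\varepsilon>0$ and a bounded subset of $Z_0$. There is $\eta'>0$ such that, for all large $N$ and every $Y$ finitely supported in that set and independent of $X$,**
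$$H[A^NY]\ge\varepsilon N\ \Longrightarrow\ H[A^N(X+Y)]\ge N(h+\eta').\tag{4}$$

We first find many scales at which $Y$ is spread out. Fix an integer $r\geq 1$, and let $Q_i$ be the cell of $A^{ir}Y$. For a given $i\ge1$, let $Y'$ be a conditionally independent copy of $Y$ given $Q_0,\dots,Q_{i-1}$. Then $|A^{ir}(Y-Y')|\le R:=C\|A\|^r$. With $p_i=\mathbb P(|A^{ir}(Y-Y')|\ge1)$, we get
$$H(Q_i\mid Q_0,\dots,Q_{i-1})=H(Q_i\mid Q_0,\dots,Q_{i-1},Y')\le C+Crp_i.$$
Take $r\ge3C/\varepsilon$ and sum over $i\le N/r$. This gives $\sum p_i\ge\varepsilon N/(3Cr)$ for large $N$. So there is $\delta>0$, independent of $N$ and $Y$, for which at least $\delta N$ integers $j\le N$ are *good*, meaning that some exchangeable pair $(Y,Y')$ satisfies
$$\mathbb P(1\le|A^j(Y-Y')|\le R)\ge\delta.$$

Choose large integers $m,K,k$, in that order, independently of $N$ and $Y$. Let $S$ be a sum of $k$ independent copies of $Y$, independent of the digits, and put $b_j=H[A^j(X+S)]$. Conditioning on $S$ and $e_1,\dots,e_{j-m}$ in (E2) gives
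$$b_j-b_{j-m}\ge a_m-O(1)=mh-o(m)\qquad(j\ge m).\tag{5}$$

Now let $j\ge m$ be good. Realize the summands of $S$ as the first members of independent exchangeable pairs as above, and condition on the unordered pairs. Then
$$A^jS=\text{const}+\sum_i\xi_iv_i,$$
where the $\xi_i\in\{0,1\}$ are independent fair bits. If $k$ is large, then with probability at least $3/4$ some $K$ of the $v_i$ lie within $1/K$ of a single $v\in Z_0$ with $1\le|v|\le R$. This follows from the law of large numbers and the pigeonhole principle. After conditioning on the other bits,
$$A^jS=\text{const}+\beta v+O(1),\qquad\beta\sim\operatorname{Bin}(K,\tfrac12).$$

Put $q=\lfloor1/|A^{-m}v|\rfloor$. For large $m$ we have $1\le q\le\|A^m\|$ and $v'=qA^{-m}v\in\Theta$. If $K$ is large, at least $3/4$ of the binomial law is a mixture of uniform laws on $q$ consecutive integers. To see this, cut $\mathbb Z$ into blocks of length $q$ and take the minimum of the mass function on each block.

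Condition also on the component of this mixture. On an event of probability at least $1/2$ we then have
$$A^jS=\text{const}+tA^mv'+O(1),$$
with $t$ uniform on $[0,1]$ and error at most $R+1$. Condition further on $e_1,\dots,e_{j-m}$. On this event, $A^{j-m}(X+S)$ has conditional entropy $O(1)$, while $A^j(X+S)$ has conditional entropy $\varphi_m(v')+O(1)$. Off the event, condition on $S$ as in (5). By (E2) and Step 1,
$$b_j-b_{j-m}\ge m(h+\eta/2)-o(m)\qquad(j\ge m\text{ good}).\tag{6}$$

The errors in (5) and (6) do not depend on $K,k,N,Y$. Sum these inequalities over $m\le j\le N$. The left sides add up to at most $m(b_N+O(1))$. If $m$ was chosen large enough, we obtain $b_N\ge N(h+\delta\eta/4)$ for large $N$. Now (E3) gives (4), with $\eta'=\delta\eta/(8k)$.

**Step 3. Arithmetic separation gives a contradiction.**

Let $G_n$ record the cell of $M_n^u\bmod U$ and the class of $M_n\bmod W$. The image of $\mathbb Z^d$ in $\mathbb R^d/W$ is discrete and $M_n^s$ is bounded. So the first datum determines the second up to $O(1)$ choices, and $H(G_n)=nh+o(n)$. Similarly $H(M_n)=nh(0)+o(n)$. Therefore
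$$H(M_n\mid G_n)=n(h(0)-h)+o(n).\tag{7}$$
For each value $g$ of $G_n$ choose a corresponding value $m_g$ of $M_n$. Let $Y_g$ have the law of $(M_n-m_g)^u\bmod U$ given $G_n=g$. These variables lie in a fixed bounded subset of $Z_0$.

We claim that every nonzero $w\in W\cap\mathbb Z^d$ satisfies
$$|w^u\bmod U|\ge c|w|^{-d}.\tag{8}$$
By irreducibility, the dual of $W\otimes\mathbb C$ has a basis of Galois conjugate eigenfunctionals $\ell_i$ taking algebraic integer values on $W\cap\mathbb Z^d$. The product $\prod_i\ell_i(w)$ is a nonzero integer, so $|\ell_i(w)|\ge c|w|^{-d}$ for each $i$. Since $U\ne W^u$ is invariant, some $\ell_i$ vanishes on $U+(W\cap E^s)$. This proves (8).

We have $|M_n|\le C^n$. Take $N=C_1n$, with $C_1$ a large fixed integer. By (8), distinct values of $M_n$ with the same $g$ give values of $A^NY_g$ in distinct cells. By (7), the mean of $H[A^NY_g]$ is at least $2\varepsilon N$ for some fixed $\varepsilon>0$ and all large $n$. Each of these entropies is $O(N)$. Hence $H[A^NY_g]\ge\varepsilon N$ with probability at least a fixed $\delta'>0$.

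Condition on $G_n$ in (E2). Use (4) for these $g$ and the first part of (E3) for the others. This gives
$$a_{n+N}-a_n\ge\mathbb E_g\,H[A^N(X+Y_g)]-O(1)\ge N(h+\delta'\eta')-o(N).$$
The left side is $Nh+o(N)$, a contradiction. ∎

## 3. From concentration to dimension

Let $B\subset V$ be the open ball of radius $3$ about $0$. A *level-$k$ digit* is a finitely supported random vector $e\in\mathbb Z^d$ with $e^u+B\subset A^kB$. For independent copies $e_n$ put $X=\sum_{n\ge1}A^{-kn}e_n^u\in\overline B$. For invariant $U\subset V$ define
$$\gamma_U=J(V/U)^k\sup_{z\in V/U}\mathbb P\big(|(e^u\bmod U)-z|\le1\big).$$

**Lemma 3.1.** *With $C$ depending only on $A$ and $U$:*

*(a) $A^{kn}X\bmod U$ lies in any given unit ball with probability at most $(C\gamma_UJ(V/U)^{-k})^n$.*

*(b) Suppose $A|_U$ is conjugate to a similarity of ratio $\lambda>1$. If $\gamma_0\le\alpha$ and $\gamma_U\le\beta$, with $\beta\ge1$, then*
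$$\dim_H\operatorname{supp}X\ge u-\frac{\log\alpha}{k\log\lambda}-\frac{C(1+\log\beta)}k.$$

*Proof.* (a) The event confines $A^{ki}X\bmod U$ to a fixed unit ball for each $i\le n$. Given $e_1,\dots,e_{i-1}$, this confines $e_i^u\bmod U$ to a ball of bounded radius. Multiply the conditional probabilities.

(b) Put $Z=V/U$ and $r=\lambda^{-kn}$. Let $n'=C_1n$, where the integer $C_1\geq 1$ satisfies $\|A^{-1}\|^{C_1}\le1/\lambda$. The image in $Z$ of $A^{kn'}B(x,r)$ is an ellipsoid containing a unit ball. It is therefore covered by $O(r^{\dim Z}J(Z)^{kn'})$ unit balls.

Two points of $B(x,r)$ that map into the same one of these balls differ by $A^{-kn'}y_1+y_2$, with $|y_1|\le2$ and $y_2\in U$. Then $|y_2|\le4r$, so their images under $A^{kn}$ differ by $O(1)$. Thus each of the balls confines $A^{kn}X$ to a ball of bounded radius in $V$.

Apply the argument of (a) in $V$ for $i\le n$, and in $Z$ for $n<i\le n'$. Since $J(U)=\lambda^{\dim U}$,
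$$\mathbb P(X\in B(x,r))\le Cr^{\dim Z}J(Z)^{kn'}\big(C\alpha J(V)^{-k}\big)^n\big(C\beta J(Z)^{-k}\big)^{n'-n}\le r^u\alpha^n(C\beta)^{n'}.$$
The mass distribution principle finishes the proof. ∎

## 4. Self-affine subsets of the boundary

Let $\Omega$ be as in Theorem C. Passing to a power of $A$ preserves the hypotheses and $\kappa^u$. In §§4–5 we may therefore assume that real eigenvalues are positive, and that no ratio of distinct eigenvalues is a root of unity.

Let $\Lambda=\{m\in\mathbb Z^d:|m^s|\le\rho\}$. Choose $\rho$ so large that $A\Lambda+e\subset\Lambda$ whenever $e$ is a digit of the system or an integer vector with $|e^s|\le1$. By induction, $A^n\Omega$ is a finite union of sets $\Omega_b+m^u$ with $m\in\Lambda$.

A *patch* is a set
$$(A^n\Omega-m^u)\cap B,\qquad n\ge0,\ m\in\Lambda.$$
**There are only finitely many patches**, because each is a union of sets $(\Omega_b+e^u)\cap B$ with $e$ in a fixed bounded subset of $\mathbb Z^d$.

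A patch $P'$ is a *descendant* of a patch $P$ via $(j,e)$, where $j\ge0$ and $e\in\mathbb Z^d$, if
$$e^u+B\subset A^jB,\qquad(A^jP-e^u)\cap B=P'.$$
This relation is transitive: $(j,e)$ followed by $(j',e')$ gives $(j+j',A^{j'}e+e')$. The map $z\mapsto A^{-j}(z+e^u)$ sends $B\cap\partial P'$ into $B\cap\partial P$.

Fix a nonzero invariant subspace $U_0\subset V$. Call $P$ *active* if, for some $w\in U_0$, we have $1_P(z)\ne1_P(z+w)$ on a subset of $B\cap(B-w)$ of positive measure. Active patches exist, since the bounded set $\Omega$ has positive measure and so is not almost invariant under translation by a unit vector.

By finiteness, we can choose an active patch $P$ that is a descendant of each of its active descendants. For a concentric open ball $B'$ smaller than $B$, put
$$\Delta(w)=\{z\in B'\cap(B'-w):1_P(z)\ne1_P(z+w)\}.$$
Fix $B'$ and $w_0\in U_0$ so that $\Delta(w_0)$ has positive measure.

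**Proposition 4.1.** *Let $U_0\subset U\subset V$ with $U$ invariant, and let $c_0>0$. Suppose that $j$ is large, $w\in U_0$ and $|A^jw|\le1$. Suppose that the cosets of $U$ meeting $\Delta(w)$ in measure at least $\theta>0$ form a set of measure at least $c_0$ in $V/U$. Then there is a level-$k$ digit, with $j\le k\le j+C$, such that*
$$\gamma_0\le C/\theta,\qquad\gamma_U\le C,$$
*and $\operatorname{supp}X$ lies in an affine copy of $\partial\Omega$. The constant $C$ is independent of $j,w,\theta$.*

(If $V/U$ is a point, it has measure $1$.)

*Proof.* Consider the $e\in\mathbb Z^d$ with $|e^s|\le1$ and $\operatorname{dist}(e^u,A^jB')\le1$. The closed unit balls about these $e^u$ cover $A^jB'$. For large $j$, each $P_e=(A^jP-e^u)\cap B$ is a patch and a descendant of $P$ via $(j,e)$.

If $P_e$ is inactive, the unit ball about $e^u$ meets $A^j\Delta(w)$ in a null set, since $A^jw\in U_0$ and $|A^jw|\le1$. By Fubini's theorem, there is therefore a set of cosets of $U$, of measure at least $cJ(V/U)^j$, each passing within distance $1$ of $e^u$ for at least $c\theta J(U)^j$ vectors $e$ with $P_e$ active. By the pigeonhole principle, after reducing $c$ we may require all these $P_e$ to equal a single active patch $P'$.

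Select $p\ge cJ(V/U)^j$ of these cosets at mutual distances at least $5$. For each, select exactly $q=\lceil c\theta J(U)^j\rceil$ of its vectors. The resulting set $D'$ has $pq$ elements. A unit ball in $V$ contains the images of $O(1)$ of them, and a unit ball in $V/U$ contains the images of at most $q$.

The patch $P$ is a descendant of $P'$ via a pair $(j_0,e_0)$ depending only on $P'$. Put $k=j+j_0$, and let $e$ be uniform on $A^{j_0}D'+e_0$. Since $A^{j_0}$ does not decrease distances in $V$ or $V/U$,
$$\gamma_0\le\frac{CJ(V)^k}{pq}\le\frac C\theta,\qquad\gamma_U\le\frac{J(V/U)^k}p\le C.$$
Finally, $P$ is its own descendant via $(k,e)$ for every value of $e$. So the maps $z\mapsto A^{-k}(z+e^u)$ preserve the nonempty set $B\cap\partial P$. Their attractor $\operatorname{supp}X$ lies in the closure of that set, and hence in some $A^n\partial\Omega-m^u$. ∎

## 5. Proof of Theorem C

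### Part 1: the sharp bound

Let $\lambda,\lambda'$ be conjugate eigenvalues with $|\lambda|\ge|\lambda'|>1$. Choose a rational invariant subspace $W$ on which the characteristic polynomial of $A$ is their minimal polynomial. By our normalization, every power of $A|_W$ has distinct, mutually conjugate eigenvalues, and so has irreducible characteristic polynomial. Let $V_\lambda,V_{\lambda'}\subset W^u$ be the corresponding real invariant lines or planes.

Use §4 with $U_0=V_{\lambda'}$ and $U=W^u$. Given a large $j$, put $L=\lceil|A^jw_0|\rceil\le C|\lambda'|^j$ and $w=w_0/L$. Since $B'$ is convex,
$$\Delta(w_0)\subset\bigcup_{0\le i<L}(\Delta(w)-iw).$$
So Proposition 4.1 applies with $\theta=c|\lambda'|^{-j}$ and a fixed $c_0$. For arbitrarily large $k$ it gives a level-$k$ digit with $\gamma_0\le C|\lambda'|^k$ and $\gamma_{W^u}\le C$. All constants below are independent of $k$.

Use the notation of §2 for this digit and the matrix $A^k$. Lemma 3.1(a) gives
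$$h(0)\ge k\log\frac{J(V)}{|\lambda'|}-C,\qquad h(W^u)\ge k\log J(V/W^u)-C.$$
Put $Z=V/V_\lambda$. Since $J(V)/|\lambda'|\ge J(Z)$, Theorem 2.1 yields
$$h(V_\lambda)\ge k\log J(Z)-C_2\tag{9}$$
for some $C_2>0$.

The image of $M_n^u$ in $Z$ occupies $O(J(Z)^{kn})$ cells. Call a cell *heavy* if its probability exceeds $\exp(3C_2n)J(Z)^{-kn}$. If heavy cells had total probability at least $1/2$, the entropy would be at most $nk\log J(Z)-\frac32C_2n+O(1)$. For large $n$ this contradicts (9).

Fix such an $n$, and condition $M_n$ to avoid the heavy cells. The result is a level-$kn$ digit whose attractor lies in the previous one. By Lemma 3.1(a) and the definition of heavy cells, it satisfies
$$\gamma_0\le(C|\lambda'|^k)^n,\qquad\gamma_{V_\lambda}\le C^n.$$
Lemma 3.1(b) gives
$$\dim_H\partial\Omega\ge u-\frac{\log|\lambda'|}{\log|\lambda|}-\frac Ck.$$
Let $k\to\infty$. ∎

### Part 2: irrational rotations

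There is an invariant plane $U\subset V$ on which, in suitable coordinates, $A$ is $|\lambda|$ times rotation by an angle $\phi\notin\pi\mathbb Q$.

**Claim.** *For almost every $x\in V$, there is no point of $x+U$ at which the blow-ups of $\Omega\cap(x+U)$ converge in $L^1_{\rm loc}$ to a half-plane.*

Let $K\subset\mathbb T^d$ be the image of $\bigcup_b\partial\Omega_b+\{y\in E^s:|y|\le\rho\}$. It is compact and nowhere dense. It contains the image of $A^n\partial\Omega$ for all $n\geq 0$, because $m^u\equiv-m^s\pmod{\mathbb Z^d}$. Fix $p\notin K$. Let $\mathbb T_U$ be the closure of the image of $U$ in $\mathbb T^d$. All but countably many lines through $0$ in $U$ are dense in $\mathbb T_U$. Fix such a line $\ell_0$.

The map $A$ is mixing on $\mathbb T^d$, so its product with rotation by $\phi$ is ergodic. Thus $(A^nx,n\phi)$ accumulates at every point of $\mathbb T^d\times\mathbb R/2\pi\mathbb Z$, for almost every $x\in\mathbb R^d$. This property is unchanged by adding a vector of $E^s$, so it holds for almost every $x\in V$.

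Take such an $x$. Suppose the blow-ups at $z\in x+U$ converge to a half-plane bounded by $\ell$. Choose $n_i\to\infty$ with $A^{n_i}x\to p$ and $A^{n_i}\ell\to\ell_0$. Along a subsequence, $A^{n_i}z\to p'\in p+\mathbb T_U$ and the sets $A^{n_i}((\Omega-z)\cap U)$ converge to a half-plane bounded by $\ell_0$. Every disc in $U$ centred on $\ell_0$ then eventually meets $A^{n_i}(\partial\Omega-z)$. Hence $p'+\ell_0\subset K$, and so $p\in p'+\mathbb T_U\subset K$. This contradiction proves the claim.

Now use §4 with $U_0=U$. For a set $F$ of cosets $y$ of positive measure, $P\cap y$ is neither null nor conull in the disc $B'\cap y$. By De Giorgi's theorem [AFP, Theorem 3.59], such a set, if it has finite perimeter in the disc, blows up to a half-plane at some point. By the claim, the perimeter is infinite for almost every $y\in F$. For these $y$ and a basis $w_1,w_2$ of $U$,
$$\tau^{-1}\sum_{i=1}^2\operatorname{area}(\Delta(\tau w_i)\cap y)\longrightarrow\infty\qquad(\tau\downarrow0).$$
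Otherwise both distributional derivatives of the indicator function would be finite measures.

Take $\tau=c|\lambda|^{-j}$, so that $|A^j\tau w_i|\le1$. Given $M$, for large $j$ one of the vectors $\tau w_i$ satisfies the hypothesis of Proposition 4.1 with $\theta=M|\lambda|^{-j}$ and $c_0=|F|/4$. We obtain $\gamma_0\le C|\lambda|^k/M$ and $\gamma_U\le C$, with $C$ independent of $M$. By Lemma 3.1(b),
$$\dim_H\partial\Omega\ge u-1+\frac1k\Big(\frac{\log M}{\log|\lambda|}-C\Big).$$
This exceeds $u-1$ when $M$ is large. ∎

### Part 3: Jordan blocks

We use the following consequence of Eilenberg's inequality [Mat, Theorem 7.7].

**(S)** If a subset of $\mathbb R^n$ has $\sigma$-finite $\mathcal H^{n-1}$ measure, then its intersection with almost every translate of a given $m$-plane has $\sigma$-finite $\mathcal H^{m-1}$ measure.

Suppose $\mathcal H^{u-1}$ is $\sigma$-finite on $\partial\Omega$. By part 2 and our normalization, all eigenvalues on $V$ are real and positive. So there are $\lambda>1$ and independent $v,f\in V$ with
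$$A^n(tf+sv)=\lambda^n\big(tf+(s+nt)v\big).\tag{10}$$
Let $\pi:V\to Z=V/\mathbb Rv$ be the projection, and call its fibres *vertical lines*.

Let $\Gamma\subset\partial\Omega$ be the Borel set of points $z$ such that every open vertical interval about $z$ meets both $\Omega$ and its complement in positive length. It is closed in each vertical line. By connectedness, it meets every vertical line through $\operatorname{int}\Omega$. By (S), almost all these intersections are countable, and so have an isolated point.

Consequently there are an open slab $\Sigma$ transverse to $v$ and a set $F\subset Z$ of positive measure with the following property. For $y\in F$, the set $\pi^{-1}(y)\cap\Gamma\cap\Sigma$ is a single point $g(y)$, and these points stay a fixed positive distance from $\partial\Sigma$. (Countably many slabs suffice, and projections of Borel sets are measurable.)

A *level-$n$ window* is a set $\mathcal W=A^{-n}(m^u+B)$ with $m\in\Lambda$. The windows of each level cover $V$. The number $J(Z)^n|\pi(\Gamma\cap\mathcal W)|$ depends only on the corresponding patch. It is therefore either $0$ or at least a fixed $c>0$. Removing a null set from $F$, we may assume that it is at least $c$ for every window meeting $g(F)$.

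Let $E_n$ be the image under $A^{-n}$ of the closed unit ball of $Z$. Lebesgue's density theorem holds for the nested ellipsoids $7E_n$ [St, Chapter I]. Let $F_1\subset F$ be a Borel set of density points, of full measure in $F$. We claim that for $y_0\in F_1$ and all large $n$,
$$A^ng(F\cap(y_0+E_n))\text{ is covered by }O(1)\text{ balls of radius }12.\tag{11}$$
Take points $y_i\in F\cap(y_0+E_n)$ with the $A^ng(y_i)$ more than $12$ apart, and level-$n$ windows $\mathcal W_i\ni g(y_i)$. These windows are disjoint, and for large $n$ they lie in $\Sigma$. So the sets $F\cap\pi(\Gamma\cap\mathcal W_i)$ are disjoint. Each $\pi(\mathcal W_i)$ lies in $y_0+7E_n$. Since $y_0$ is a density point, each of the disjoint sets has measure at least $\frac c2J(Z)^{-n}$ for large $n$. There are therefore $O(1)$ of them, which proves (11).

By Fubini's theorem and (S), some line $\ell\subset Z$ parallel to $\pi f$ meets $F_1$ in positive length, while $\partial\Omega\cap\pi^{-1}\ell$ has $\sigma$-finite length. Let $\nu$ be the image under $g$ of length measure on $F_1\cap\ell$.

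Let $y_0\in F_1\cap\ell$. Suppose two points of $\pi^{-1}\ell$ lie within $\lambda^{-n}$ of $g(y_0)$, and their images under $A^n$ lie in the same ball of (11). If their difference is $tf+sv$, then (10) shows that both $|s|$ and $|s+nt|$ are $O(\lambda^{-n})$. Hence $|t|=O(\lambda^{-n}/n)$, and so
$$\nu\big(B(g(y_0),\lambda^{-n})\big)=O(\lambda^{-n}/n).$$
Thus $\nu$ has upper $1$-density zero $\nu$-almost everywhere. It therefore vanishes on every set of finite length [Mat, Theorem 6.9]. But $\nu$ is nonzero and carried by $\partial\Omega\cap\pi^{-1}\ell$, a contradiction. ∎

## 6. Partitions with small boundary

In this section $A$ is expanding or unimodular. A *Markov cover* is a locally finite, $\mathbb Z^d$-periodic cover of $\mathbb R^d$ by rectangles, possibly overlapping, whose members satisfy
$$AR^u=\bigcup_{S:\,R\to S}S^u,\qquad S^s=\bigcup_{R:\,R\to S}AR^s.\tag{12}$$
The second condition is omitted when $E^s=0$. The *faces* of the cover are the sets $\partial R^u\subset E^u$ and $\partial R^s\subset E^s$. The next lemma is Bowen's argument from [B1, Theorem 3.12].

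**Lemma 6.1.** *Every Markov cover yields a Markov partition whose boundary is locally contained in finitely many sets $\partial R^u+E^s$ and $E^u+\partial R^s$, with $R$ in the cover.*

*Proof.* Let $\mathcal N(x)$ be the finite set of members that meet some member containing $x$. Write $x\sim y$ if, for every $S\in\mathcal N(x)$,
$$x^u\in S^u\iff y^u\in S^u,\qquad x^s\in S^s\iff y^s\in S^s.$$
In that case $x$ and $y$ lie in the same members, so $\mathcal N(x)=\mathcal N(y)$. Thus $\sim$ is an equivalence relation. Its classes are bounded product sets forming a locally finite periodic partition. Their boundaries lie in the nowhere dense sets listed in the lemma.

Suppose $Ax\sim Ay$ and $x^s=y^s$. We show $x\sim y$. Let $x\in R$, $z\in R\cap S$ and $x^u\in S^u$. By (12), choose $R\to R'$ and $S\to S'$ with $Ax^u\in R'^u\cap S'^u$. Then $Ax\in R'$ and $Ax^u+Az^s\in R'\cap S'$, so $S'\in\mathcal N(Ax)$. Hence $Ay^u\in S'^u\subset AS^u$, that is, $y^u\in S^u$. Taking $S=R$ gives $y\in R$. By symmetry in $x$ and $y$, we conclude that $x\sim y$.

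Likewise, $x\sim y$ and $x^u=y^u$ imply $Ax\sim Ay$. This is trivial if $E^s=0$, and otherwise follows by using $A^{-1}$.

So whenever the image of one class meets another class, the two inclusions defining $\to$ hold for these classes. The closures of the nonempty interiors of the classes form the required partition. ∎

Three operations preserve Markov covers, as one checks directly from (12).

- A product of covers is a cover for the direct sum of the matrices.
- If $\mathcal C$ is a cover for $A^k$, then $\bigcup_{0\le j<k}A^{-j}\mathcal C$ is a cover for $A$.
- If $A=GA'G^{-1}$ with $G$ rational, scale $G$ so that $G\mathbb Z^d\supset\mathbb Z^d$. Then $G$ carries covers for $A'$ to covers for $A$.

These operations preserve polyhedrality, and they preserve lower bounds on the Hausdorff or box codimension of the faces. We may therefore pass to a power and treat rational blocks separately.

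**Proposition 6.2.** *For every $\varepsilon>0$, some Markov partition has boundary of upper box dimension at most $d-\kappa(A)+\varepsilon$.*

*Proof.* By primary decomposition we may assume that all eigenvalues are conjugate. Let $L=A^k$, with $k$ so large that $\|L^{-1}|_{E^u}\|$ and $\|L|_{E^s}\|$ are at most $1/2$. Let $Q^u,Q^s$ be the closed balls of radius $2$ in $E^u,E^s$, and put $D=\mathbb Z^d\cap(LQ^u+Q^s)$. Define $T=T^u+T^s$ by
$$T^u=\Big\{\sum_{n\ge1}L^{-n}e_n^u:e_n\in D\Big\},\qquad T^s=\Big\{-\sum_{n\ge0}L^ne_{-n}^s:e_{-n}\in D\Big\}.\tag{13}$$
We have $m+T\to Lm+e+T$ for $e\in D$, and the integer translates of $T$ satisfy (12) for $L$.

The set $T$ contains the unit ball. Indeed, given $|x|\le1$, choose $m_n\in\mathbb Z^d$ within distance $1$ of $L^nx$, with $m_0=0$. Then $e_n=m_n-Lm_{n-1}$ lies in $D$, and the sums in (13) telescope to $x^u$ and $x^s$. So the translates of $T$ form a Markov cover for $L$.

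The set $T^u$ lies in the ball of radius $4$. Hence $LT^u=D^u+T^u$ lies within distance $4$ of $LQ^u$. It also contains every point of $LQ^u$ at distance at least $1$ from $\partial(LQ^u)$. It follows that
$$L\,\partial T^u\subset D_*^u+\partial T^u,\qquad D_*=\{e\in D:\operatorname{dist}(e^u,\partial(LQ^u))\le8\}.$$
Take norms and determinants on $E^u$. Comparing volumes gives $\#D_*\le C|\det L|\,\|L^{-1}\|$, with $C$ independent of $k$.

The $\|L\|^{-n}$-neighbourhood of $\partial T^u$ is covered by $(\#D_*)^n$ translates of the image under $L^{-n}$ of a ball of radius $5$. Its volume is therefore at most $C(C\|L^{-1}\|)^n$. Thus
$$\overline{\dim}_B\,\partial T^u\le u+\frac{\log(C\|L^{-1}\|)}{\log\|L\|}\longrightarrow u-\kappa^u(A)\qquad(k\to\infty).$$
In the unimodular case the same argument applies to $T^s$, with the matrix $L^{-1}$ and the digit set $-L^{-1}D=\mathbb Z^d\cap(Q^u+L^{-1}Q^s)$. Now apply Lemma 6.1. ∎

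**Proposition 6.3.** *If all eigenvalues are elementary, some Markov partition has boundary of Hausdorff dimension $d-1$. If $A$ is also diagonalizable, there is a polyhedral one.*

*Proof.* Pass to a power and use the Jordan form over $\mathbb Q$. We may assume that $A$ has $r$ equal diagonal blocks $A_0$, identity blocks just above them, and zeros elsewhere. Here $A_0$ is an integer $\lambda\ge2$, or a matrix in $SL_2(\mathbb Z)$ with eigenvalues $\lambda>1$ and $\lambda^{-1}$. It has a Markov partition by unit intervals or by parallelograms [AW]. This settles the diagonalizable case, where $r=1$.

Choose representatives $R_a$ of these rectangles modulo the lattice. Form a graph $\mathcal G$ with an edge from $a$ to $b$, labelled by the lattice vector $e$, whenever $\operatorname{int}A_0R_a$ meets $\operatorname{int}(R_b+e)$. The paths of length $n$ from $a$ subdivide $R_a^u$ into $O(\lambda^n)$ intervals. An infinite path $\omega$ codes the point $\psi(\omega)=\sum_{n\geq 1}\lambda^{-n}e_n^u$.

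The product graph $\mathcal G^r$ has labels in $\mathbb Z^d$. For each vertex $a$ of $\mathcal G^r$, define $T_a=T_a^u+T_a^s$ by (13) with $L=A$, using paths leaving $a$ for $T_a^u$ and paths entering $a$ for $T_a^s$. The integer translates of the $T_a$ satisfy (12).

*These translates cover $\mathbb R^d$.* Given $x$, it suffices to find a path with labels $e_n$ and integer vectors $m_n=Am_{n-1}+e_n$ such that $A^nx-m_n$ is bounded. Then $x-m_0$ lies in some $T_a$, by telescoping. Here $n$ ranges over $\mathbb Z$, or over $n\ge0$ in the expanding case.

For $r=1$ this is the usual Markov coding. In general, construct the blocks $m_n^{(i)}$ in the order $i=r,\dots,1$, with $m_n^{(r+1)}=0$. Let $p_n$ be the integer solution of $p_n=A_0p_{n-1}+m_{n-1}^{(i+1)}$ with $p_0=0$. Put $y_n=(A^nx)^{(i)}-p_n$. Then $y_n-A_0y_{n-1}$ is bounded, so by hyperbolicity $y_n=A_0^ny+O(1)$ for some $y$. Code $y$ by a path in $\mathcal G$, with integer vectors $m_n'$, and put $m_n^{(i)}=p_n+m_n'$.

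*The faces have Hausdorff dimension at most $r-1$.* Call an infinite path in $\mathcal G$ *regular* if the point it codes is interior to each of its subdivision intervals. All but countably many paths are regular. If $\omega$ is regular, every point close to $\psi(\omega)$ is coded by a path close to $\omega$.

A path $(\omega^1,\dots,\omega^r)$ codes a point of $T_a^u\subset E^u\cong\mathbb R^r$ whose $i$th coordinate has the form
$$\psi(\omega^i)+f_i(\omega^{i+1},\dots,\omega^r),$$
with $f_i$ continuous. If every $\omega^i$ is regular, we can code any nearby point by solving for the coordinates in the order $i=r,\dots,1$. The coded point is then interior to $T_a^u$.

Thus $\partial T_a^u$ lies in countably many sets, each obtained by fixing one $\omega^i$. For every $n$, such a set is covered by $O(\lambda^{(r-1)n})$ sets of diameter $O(n^r\lambda^{-n})$. So $\dim_H\partial T_a^u\le r-1$. The same argument applies to $T_a^s$ in the unimodular case.

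Lemma 6.1 now gives a partition with $\dim_H\partial\mathcal M\le d-1$. The reverse inequality holds for the boundary of any bounded set with nonempty interior. ∎

## 7. Proof of Theorems A and B

The existence statements are Propositions 6.2 and 6.3. It remains to prove the lower bounds.

Let $\mathcal M$ be a Markov partition. Each $AR$ is covered by the rectangles whose interiors meet its interior, so $AR^u=\bigcup_{R\to S}S^u$. Hence the sets $R^u$, for representatives $R$ modulo $\mathbb Z^d$, form an integral system with nonempty interiors. In the unimodular case the sets $R^s$ form one for $A^{-1}$. Moreover,
$$\partial R=(\partial R^u+R^s)\cup(R^u+\partial R^s).$$
Theorem C(1) now gives $\dim_H\partial R\ge d-\kappa(A)$. This proves Theorem A.

Suppose $\dim_H\partial R=d-1$. Then $\kappa(A)=1$, and by Theorem C(2) every eigenvalue has a real power. Pass to a power of $A$ whose eigenvalues are all positive. Since $\kappa=1$, conjugate eigenvalues on the same side of the unit circle coincide. Each eigenvalue of this power is therefore an integer in the expanding case, and a real quadratic unit in the unimodular case. This proves Theorem B(1).

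Finally, suppose $\mathcal H^{d-1}$ is $\sigma$-finite on $\partial R$. Then $\dim_H\partial R=d-1$, so all eigenvalues are elementary. By (S), the sets $\partial R^u$ and $\partial R^s$ have $\sigma$-finite measure of codimension one. Theorem C(3) shows that $A$ is diagonalizable on both $E^u$ and $E^s$. This proves Theorem B(2). ∎
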